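\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\title{Fluctuation induced first order transition in weakly coupled multi-component $\phi^4_4$ models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks

\newcommand{\erem}{\hfill$\diamond$}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\ms}[1]{\mathsf{#1}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ff}{\mathfrak{f}}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcounter{parag}[section]
\renewcommand{\theparag}{\thesection.\arabic{parag}}
\newcommand{\para}[1]{\medskip\refstepcounter{parag}\noindent\textbf{\theparag\ #1}}
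\newcommand{\cond}[1]{\stepcounter{equation}\tag{\textbf{\theequation}}\label{#1}}

\begin{document}
\maketitle

\begin{abstract}
We study $n$-component $\phi^4$ models on $\mb Z^4$ with a strictly positive quartic interaction of small strength $g$ and an irreducible symmetry group, such as the model with cubic anisotropy. Landau theory assigns them a continuous transition. We prove that, on an open cone of couplings, they have a first order transition instead. There is a latent heat, and the magnetization jumps by $e^{-(\tau_*+o(1))/g}$, where $\tau_*$ is the time at which the one loop flow leaves the region of stability. This confirms a prediction from the 1970s. Following an idea of Lohmann \cite{Loh}, we use only a symmetric renormalization group flow, stopped at a magnetization scale. Gaussian domination takes the place of a large field analysis.
\end{abstract}

\section{Introduction}

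The subject of this paper is the phase transition of the $n$-component $\phi^4$ theory in four dimensions, whose pressure is
\begin{align}\label{pressure}
p(\nu,h)=\lim_{N\to\infty}\tfrac1{|\Lambda|}\log\int e^{-\frac12(\phi,-\Delta\phi)-\sum_{x\in\Lambda}[\frac\nu2|\phi_x|^2+gP(\phi_x)-h\cdot\phi_x]}\prod_{x\in\Lambda}\ud\phi_x .
\end{align}
Here $\Lambda=\mb Z^4/N\mb Z^4$ with $N$ even,\footnote{For the existence of the limit see \cite{LP}. The proof applies equally to any subsequential limit.} $\phi_x,h\in\mb R^n$, and $(\phi,-\Delta\phi)$ is the sum of $|\phi_x-\phi_y|^2$ over nearest neighbor bonds. The interaction $P$ is a homogeneous quartic polynomial with
\begin{align}\label{normP}
\max_{|\ms e|=1}P(\ms e)=1,\qquad \lambda:=\min_{|\ms e|=1}P(\ms e)>0 .
\end{align}
We call such a $P$ \emph{admissible} if the group $\ms G$ of orthogonal maps preserving it acts irreducibly on $\mb R^n$. Then every invariant quadratic form is a multiple of $|\phi|^2$, and $\nu$ is the only parameter to be tuned. The spontaneous magnetization is
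\begin{align}
m(\nu)=\max_{|\ms e|=1}\ \lim_{r\searrow0}\tfrac1r\big[p(\nu,r\ms e)-p(\nu,0)\big].
\end{align}

Since $P$ is positive, the minima of $\frac\nu2|\phi|^2+gP(\phi)$ leave the origin continuously as $\nu$ decreases, and Landau theory predicts a continuous transition. The renormalization group (RG) can lead to a different answer. On the length scale $e^{\tau/g}$, it replaces $P$ by the solution of
\begin{align}\label{oneloop}
\partial_\tau P_\tau=-\tfrac1{32\pi^2}\tr\big[(P_\tau'')^2\big],\qquad P_0=P,
\end{align}
where $P''$ is the Hessian. For $P=|\phi|^4$ the solution stays positive. With more than one quartic coupling, $\min_{|\ms e|=1}P_\tau(\ms e)$ may reach zero at a finite time $\tau_*$. Such a runaway flow has long been taken to signal a \emph{fluctuation induced first order transition}, at which the magnetization jumps by an amount
\begin{align}\label{conj}
e^{-(\tau_*+o(1))/g}\qquad\text{as}\qquad g\searrow0 .
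\end{align}
The prediction goes back to \cite{CW,GW} in field theory and to \cite{BKM,Rud,IA} in statistical mechanics. See \cite{BTW,ASYZ} for later approximate and numerical studies of the mechanism.

To our knowledge, it has not been proven for any $P$. The rigorous RG analyses of the infrared behavior of $\phi^4_4$ \cite{GK,FMRS,HT,BBS,Loh} treat $P=|\phi|^4$, and they control large fields through the positivity of the running coupling. This is the very property that fails here. Reflection positivity yields first order transitions that are driven by a large entropy \cite{KS,ES}, or that are already present in mean field theory \cite{BC}. It also yields the selection of ordered states by spin waves \cite{BCK}. In those results the competing phases are distinguished by a leading order computation. In our problem, the relevant free energy densities are of size $e^{-4\tau_*/g}$, which is smaller than every power of $g$.

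Our starting point is Lohmann's derivation \cite{Loh} of the critical isotherm for $n=1$. He observed that the magnetization can be found without following any flow with broken symmetry. One stops the symmetric flow at the scale where the rescaled magnetization is of order $g^{-1/4}$, translates the field, and concludes in a single step. We use the same scale. His last step, a cluster expansion around a stable minimum, is not available to us, and neither is an exact flow to start from. We replace both by two variational bounds, which need only an approximate flow and are indifferent to the sign of the coupling. The result is the following.

\begin{thm}\label{mainthm}
For each $n\geq2$ there are $\lambda_0,g_0,\tau_0,C>0$ with the following property. Let $P$ be admissible with $\lambda\leq\lambda_0$, and let $0<g\leq g_0$. Then $0<\tau_*\leq\tau_0/2$, and there is a $\nu_*\in\mb R$ such that:
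\begin{enumerate}
\item The magnetization is discontinuous at $\nu_*$. We have $m(\nu)\leq e^{-\tau_0/g}$ for all $\nu>\nu_*$, while
\begin{align}\label{jump}
e^{-\tau_*/g-C/\sqrt g}\ \leq\ m(\nu_*)\ \leq\ \lambda^{-\frac12}\,e^{-\tau_*/g+C/\sqrt g}.
\end{align}
\item The function $p(\cdot,0)$ is not differentiable at $\nu_*$. Its one sided derivatives satisfy
\begin{align}\label{latent}
\partial_\nu^+p(\nu_*,0)-\partial_\nu^-p(\nu_*,0)=\tfrac12\,\ms a_{\tau_*}\,m(\nu_*)^2\,(1+\mc E),\qquad|\mc E|\leq Cg^{\frac14}\leq\tfrac12,
\end{align}
where $\ms a_\tau=\exp\big(-\frac1{8\pi^2}\int_0^\tau\tr P_\sigma''(\ms e)\ud\sigma\big)$, for any unit vector $\ms e$.
\end{enumerate}
\end{thm}

\begin{rem}
The standard example is the model with cubic anisotropy,
\[
gP(\phi)=\tfrac{g_1}4|\phi|^4+\tfrac{g_2}2\sum_{a<b}(\phi^a)^2(\phi^b)^2 .
\]
The Theorem gives a first order transition for all $0<g_1\leq c\,g_2$ and $g_2\leq c$, with $c=c(n)>0$. Evaluating (\ref{oneloop}) on a coordinate axis gives $\tau_*/g=\frac{8\pi^2g_1}{(n-1)g_2^2}(1+O(g_1/g_2))$. The ratio $g_1/g_2$ can be held fixed as the couplings tend to zero, so the transition can be arbitrarily weak. Matrix models with symmetry $O(r)\times O(r')$ or $U(r)\times U(r)$ are further examples.\erem
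\end{rem}

\begin{rem}
Two things are expected but are not proven here. One is that $m(\nu)$ is exactly zero for $\nu>\nu_*$. We only show that it is exponentially smaller than the jump. The other is that (\ref{conj}) holds whenever $\tau_*<\infty$. Our method needs $\tau_*$ to be below a constant that depends on $n$, for the reason given in paragraph \ref{heurlf}.\erem
\end{rem}

\begin{rem}
Besides \cite{Loh}, we borrow the following ideas. The flow equation is Polchinski's \cite{Pol}, treated in position space in the spirit of \cite{BK}, with gradient fields handled as in \cite{GMR}. Its links with entropy and stochastic control are reviewed in \cite{BBD}. Approximate flows were used for nonperturbative ultraviolet problems in \cite{BG,Du,GM}. The strategy of forcing a jump by combining an infrared bound with a forbidden range of magnetizations is that of \cite{BC}. What we add is a truncation at a degree of order $1/g$, which remains accurate under Gaussian domination for order $1/g$ scales, even past the loss of stability.\erem
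\end{rem}

\noindent
Section \ref{sinput} collects the facts we take from the literature. Section \ref{sheur} explains the argument informally. The truncated flow is constructed in section \ref{sflow}, and section \ref{sbounds} turns it into upper and lower bounds on the free energy. These are compared in section \ref{sproof} to prove Theorem \ref{mainthm}. The appendix contains some elementary kernel estimates.

\begin{rem}\textbf{Smallness conditions.} We choose, in this order, a truncation parameter $\epsilon$, then $\tau_0$, then $\lambda_0$, and last $g_0$. Each is small depending on $n$ and on the earlier ones. Conditions on the first three carry boldface equation numbers, and $g$ is always taken as small as needed. We set
\begin{align}
k=\lfloor\epsilon/g\rfloor,\qquad \ell_t=\sqrt{1+t},\qquad\text{and define $T$ by }\ \ell_T=e^{\tau_0/g}.
\end{align}
\textbf{Thermodynamic limit.} The limit $N\to\infty$ is taken first, with all other parameters fixed.\\[3pt]
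\textbf{Notation.} Constants $C,c>0$, and those in $O(\cdot)$, depend only on $n$. Before section \ref{sproof} they are also independent of the choice of $\epsilon$ and $\tau_0$. The symbol $\nabla^\alpha$ is either the identity ($|\alpha|=0$) or one of the four forward differences ($|\alpha|=1$). Lattice distances are $\ell^1$ distances, and $\Vert\cdot\Vert_q$ is the $L^q$ norm of a random variable.\erem
\end{rem}

\section{The input from \cite{FSS}}\label{sinput}

\para{Phases.} The pressure is a finite convex function of $(\nu,h)$. We call $(\rho,M)\in\mb R\times\mb R^n$ a \emph{phase at $\nu$} if it is a limit of $(-2\partial_\nu p,\nabla_hp)$ along points of differentiability that converge to $(\nu,0)$. There is a phase at every $\nu$. The phases are bounded for bounded $\nu$, and the set of all triples $(\nu,\rho,M)$ is closed. By \cite[Theorems 23.4 and 25.6]{Roc},
\begin{align}\label{phases}
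m(\nu)=\max|M|,\qquad \partial^+_\nu p(\nu,0)-\partial^-_\nu p(\nu,0)=\tfrac12(\max\rho-\min\rho),
\end{align}
where the extrema are over the phases at $\nu$.

Let $(\nu',h)$ be a point of differentiability, with $(\rho',M')=(-2\partial_\nu p,\nabla_hp)$. In the corresponding measure on $\Lambda$, convexity gives $\E|\phi_x|^2\to\rho'$. The exponential Chebyshev inequality shows that $\bar\phi=|\Lambda|^{-1}\sum_x\phi_x$ converges to $M'$ in every $L^q$, $q<\infty$.

\para{Gaussian domination.} The following result holds regardless of the shape of the single site potential.

\begin{thm}[\cite{FSS}]\label{thmfss}
For all $\nu,h$ and even $N$, and all $f:\Lambda\to\mb R^n$ with $\sum_xf_x=0$, the probability measure defined by the integrand of (\ref{pressure}) satisfies $\E\, e^{(f,\phi)}\leq e^{\frac12(f,(-\Delta)^{-1}f)}$.
\end{thm}

\noindent
We use it in the following form. Here and below, $A=-\Delta+\mu$ with $\mu>0$.

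\begin{lem}\label{lemmom}
Let $\phi$ have the law belonging to a point of differentiability as above. Let $\xi_t$ be a centered Gaussian field with covariance at most $e^{-tA}A^{-1}$. Let $\psi_t$ be either $\xi_t$ or $e^{-tA}(\phi-M')+\xi_t$. Then $\E\psi_{t,x}\to0$, and for large $N$,
\begin{align}\label{moments}
\Vert\nabla^\alpha\psi^a_{t,x}\Vert_q\leq C_1\sqrt q\ \ell_t^{-1-|\alpha|}\qquad\text{for all }x,a,\alpha,\quad t\leq T,\quad 1\leq q\leq4k,
\end{align}
with a numerical constant $C_1$.
\end{lem}

\begin{proof}
Let $\omega(\mathbf p)\asymp|\mathbf p|^2$ be the symbol of $-\Delta$. By Theorem \ref{thmfss}, the variable $\nabla^\alpha e^{-tA}(\phi-\bar\phi)^a_x$ is sub-Gaussian, with variance parameter at most
\[
\tfrac1{|\Lambda|}\sum_{\mathbf p\neq0}\omega(\mathbf p)^{|\alpha|-1}e^{-t\omega(\mathbf p)}\leq C\ell_t^{-2-2|\alpha|}.
\]
The variance of $\nabla^\alpha\xi^a_{t,x}$ obeys the same bound, up to a zero mode term of at most $(\mu|\Lambda|)^{-1}$. That term tends to zero, and so does $\Vert\bar\phi-M'\Vert_{4k}$. The claim on the mean follows from translation invariance.
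\end{proof}

\section{Heuristic derivation of the jump}\label{sheur}

This section only motivates the proof, and nothing in it is used later.

\para{Shifting the field.} After the fluctuations on scales below $\ell$ have been integrated out, a constant field $M$ has an energy density of about
\begin{align}\label{landau}
\tfrac\mu2|M|^2+gP_\tau(M),\qquad\tau=g\log\ell,
\end{align}
where $\mu$ is a renormalized mass. The remaining fluctuations have size $\ell^{-1}$ and change this by $O(g|M|^2\ell^{-2})$. The neglected $\phi^6$ term is $O(g^2\ell^2|M|^6)$. The two errors balance at the magnetization scale $\ell=g^{-1/4}/|M|$ of \cite{Loh}, where both are $\sqrt g$ times $g|M|^4$. With this $\ell$, and along the direction that minimizes $P_\tau$, (\ref{landau}) becomes
\[
\tfrac\mu2|M|^2+c\,g^2|M|^4\log(|M|/M_*),\qquad M_*\approx e^{-\tau_*/g}.
\]
As $\mu$ decreases, the global minimum jumps from $0$ to $|M|\approx M_*$. An error $\sqrt g$ in $P_\tau$ corresponds to an error $g^{-1/2}$ in $\log M_*$, as in (\ref{jump}).

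\para{Large fields.}\label{heurlf} At each scale, the term of degree $2j$ in the effective action has a dimensionless coefficient of size $(Cg)^{j-1}$. By (\ref{moments}), its expectation is at most about $g^{-1}(Cgj)^j$. If we drop all terms with $j>k\approx\epsilon/g$, we therefore expect an error $e^{-k}$ in the free energy density. This estimate does not involve the sign of $P_\tau$. The error has to be compared with (\ref{landau}), which is about $e^{-4\tau_*/g}$. It is negligible if $\tau_*$ is a small enough multiple of $\epsilon$, a condition that does not involve $g$.

\para{Exclusion of intermediate values.} An approximate formula for the pressure cannot by itself distinguish a jump from a steep crossover. But (\ref{moments}) says that, in a phase with magnetization $M$, the averaged field is close to $M$ nearly everywhere. Such a phase is not a mixture of regions belonging to different minima, and so it has to pay the full energy (\ref{landau}). Values of $M$ on the barrier are thus excluded, and the magnetization must jump across them.

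\section{The truncated flow}\label{sflow}

Fix $\mu>0$. Let $H_t(x)$ be the kernel of $e^{-tA}$ on $\mb Z^4$, and $G_t=\int_0^tH_s\ud s$. To keep track of $|\phi|^2$ we add a field component $\eta$ that does not fluctuate. We write $\Phi=(\varphi,\eta)\in\mb R^{n+1}$ and
\[
P^+(\Phi)=P(\varphi)+\tfrac12\eta^2|\varphi|^2 .
\]
Primes on polynomials of $\Phi$ denote derivatives in $\varphi$ only. For small $\tau_0$, the solution of (\ref{oneloop}) with initial value $P^+$ exists on $[0,\tau_0]$ and has bounded coefficients. Since $\tr P''_\tau$ is a $\ms G$-invariant quadratic form, this solution is
\begin{align}\label{Pplus}
P^+_\tau(\Phi)=P_\tau(\varphi)+\tfrac12\ms a_\tau\eta^2|\varphi|^2+\ms b_\tau\eta^4,
\end{align}
with $\ms a_\tau=1+O(\tau)$ as in Theorem \ref{mainthm}, and $\ms b_\tau=O(\tau)$.

\para{Norms.} Let $\mc V_j$ be the space of functionals of finitely supported $\Phi:\mb Z^4\to\mb R^{n+1}$ that can be written as
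\begin{align}\label{rep}
F(\Phi)=\sum_{y\in\mb Z^4}\ \sum_{\mathbf x,\mathbf a,\boldsymbol\alpha}\ms K(\mathbf x,\mathbf a,\boldsymbol\alpha)\prod_{i=1}^{2j}\nabla^{\alpha_i}\Phi^{a_i}_{y+x_i},\qquad x_1=0,
\end{align}
with a real summable kernel $\ms K$. The kernel is not unique. With $|\boldsymbol\alpha|=\sum_i|\alpha_i|$, we define for $\ell\geq1$
\begin{align}
\Vert F\Vert_\ell=\inf_{\ms K}\sum_{\mathbf x,\mathbf a,\boldsymbol\alpha}|\ms K(\mathbf x,\mathbf a,\boldsymbol\alpha)|\ \ell^{4-2j-|\boldsymbol\alpha|}\,e^{\diam(\mathbf x)/\ell}.
\end{align}
By the \emph{coefficients} of $F$ we mean its unique symmetric kernel without gradients. Their $\ell^1$ norm is at most a multiple of $\Vert F\Vert_\ell$. By a diagonal argument and Fatou's lemma, $\Vert\cdot\Vert_\ell$ is lower semicontinuous under convergence of the coefficients. In particular, it can be taken inside integrals.

Let $F_0(v)$ be the value per site of $F$ at the constant field $v$, and put $\Loc F=\sum_yF_0(\Phi_y)$. The operations in the flow equation are
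\begin{align}
\mc D_tF=\sum_{x,y}\sum_{a\leq n}H_t(x-y)\frac{\partial^2F}{\partial\varphi^a_x\partial\varphi^a_y},\qquad
\{F,\tilde F\}_t=\sum_{x,y}\sum_{a\leq n}H_t(x-y)\frac{\partial F}{\partial\varphi^a_x}\frac{\partial\tilde F}{\partial\varphi^a_y}.
\end{align}
For $F\in\mc V_1$, $\mc D_tF$ is a constant, understood per site. We call $F$ \emph{symmetric} if it is invariant under $\ms G$, under $\eta\to-\eta$, and under the inversion $\Phi_x\to\Phi_{-x}$. All three operations preserve this property. The next Lemma is proven in the Appendix.

\begin{lem}\label{lemnorm}
There is a $C_0\geq1$, independent of $\mu$, such that the following holds for $F\in\mc V_j$, $\tilde F\in\mc V_i$, $\ell=\ell_t$ and $\ell'\geq1$.
\begin{enumerate}
\item[(i)] $\Vert\Loc F\Vert_{\ell'}\leq(\ell/\ell')^{2j-4}\Vert F\Vert_\ell$. If $\ell'\geq\ell$, then also $\Vert F\Vert_{\ell'}\leq(\ell/\ell')^{2j-4}\Vert F\Vert_\ell$.
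\item[(ii)] $\Vert\mc D_tF\Vert_\ell\leq C_0j^2\ell^{-2}\Vert F\Vert_\ell$ for $j\geq2$, and $\Vert\{F,\tilde F\}_t\Vert_\ell\leq C_0\,ij\,\ell^{-2}\Vert F\Vert_\ell\Vert\tilde F\Vert_\ell$.
\item[(iii)] If $j\in\{1,2\}$, $F$ is symmetric and $\ell'\geq\ell$, then $\Vert(1-\Loc)F\Vert_{\ell'}\leq C_0(\ell/\ell')^{j-1}\Vert F\Vert_\ell$.
\end{enumerate}
\end{lem}

\para{Construction of the flow.} Polchinski's equation is $\partial_tV=\frac12\mc D_tV-\frac12\{V,V\}_t$. Its truncation at degree $2k$ is the system
\begin{align}\label{flow}
\partial_tV_{j,t}=S_{j,t}:=\tfrac12\mc D_tV_{j+1,t}-\tfrac12\sum_{i+i'=j+1}\{V_{i,t},V_{i',t}\}_t,\qquad1\leq j\leq k,
\end{align}
where $V_{j,t}\in\mc V_j$ and $V_{k+1,t}=0$. We solve it on $[0,T]$ in the form
\begin{align}\label{inteq}
\begin{split}
V_{1,t}&=-\int_t^T\Loc S_{1,s}\ud s+\int_0^t(1-\Loc)S_{1,s}\ud s,\\
V_{j,t}&=\delta_{j,2}\ g\sum_yP^+(\Phi_y)+\int_0^tS_{j,s}\ud s\qquad(j\geq2).
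\end{split}
\end{align}

\begin{prop}\label{propflow}
There are constants $K,c$ such that, if
\begin{align}\cond{cond1}
\epsilon\leq c,\qquad\tau_0\leq c,
\end{align}
then (\ref{inteq}) has a symmetric solution which is continuous in $\mu$ and satisfies, for $t\leq T$,
\begin{gather}
\Vert V_{1,t}\Vert_{\ell_t}\leq Cg,\qquad\Vert V_{j,t}\Vert_{\ell_t}\leq(Kg)^{j-1}\quad(j\geq2),\label{bV}\\
\Vert(1-\Loc)V_{2,t}\Vert_{\ell_t}+\ell_t^2\Vert S_{2,t}\Vert_{\ell_t}\leq Cg^2.\label{bV2}
\end{gather}
\end{prop}

\begin{proof}
For constants $\vartheta\leq1$, $K$ and $K'$ to be chosen, introduce the weights
\[
w_j=\vartheta j^{-3}(Kg)^{j-1}\quad(j\geq2),\qquad w_1=32\,C_0w_2,\qquad w'=K'g^2 .
\]
Consider the symmetric paths whose coefficients are $\ell^1$-continuous in $t$, and for which
\[
|\!|\!|V|\!|\!|=\sup_{t\leq T}\max\Big\{\max_{j\leq k}w_j^{-1}\Vert V_{j,t}\Vert_{\ell_t},\ (w')^{-1}\Vert(1-\Loc)V_{2,t}\Vert_{\ell_t}\Big\}
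\]
is finite. They form a Banach space. The right hand side of (\ref{inteq}) is the sum of a constant, a linear and a bilinear term. We show that these have norms at most $\frac12$, $\frac14$ and $\frac14$. The map is then a contraction of the unit ball.

For arguments in the unit ball, Lemma \ref{lemnorm}(ii) gives
\[
\ell_s^2\Vert S_{j,s}\Vert_{\ell_s}\leq\sigma_j:=\tfrac{C_0}2\Big[(j+1)^2w_{j+1}+\sum_{i+i'=j+1}ii'\,w_iw_{i'}\Big].
\]
The functional $\mc D_s\Loc V_{2,s}$ is annihilated by $1-\Loc$. In $(1-\Loc)S_{1,s}$ we may therefore replace $V_{2,s}$ by $(1-\Loc)V_{2,s}$, which replaces $\sigma_1$ by $\sigma_1'=\frac{C_0}2(4w'+w_1^2)$. Let $I_{j,t}$ denote the integrals in (\ref{inteq}). Parts (i) and (iii) of the Lemma, together with $\ell_s^{-2}\ud s=2\ud\ell_s/\ell_s$, give
\begin{align*}
\Vert I_{j,t}\Vert_{\ell_t}&\leq\sigma_j/(j-2)\quad(j\geq3),&\Vert I_{2,t}\Vert_{\ell_t}&\leq2\sigma_2\,\tau_0/g,\\
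\Vert(1-\Loc)I_{2,t}\Vert_{\ell_t}&\leq2C_0\sigma_2,&\Vert I_{1,t}\Vert_{\ell_t}&\leq\sigma_1+2C_0\sigma_1'\,\tau_0/g .
\end{align*}
We need each right hand side to be at most a quarter of the corresponding weight. Since $\sum_{i+i'=j+1}(ii')^{-2}\leq Cj^{-2}$, we have for $3\leq j\leq k$
\[
\frac{\sigma_j}{(j-2)w_j}\leq C'\,(Kgk+w_1+\vartheta),
\]
where $C'$ depends only on $C_0$. First choose $\vartheta$ with $C'\vartheta\leq\frac1{12}$. Next choose $K$ such that $\Vert g\sum_yP^+(\Phi_y)\Vert_\ell\leq w_2/2$, which takes care of the constant term. Now $\sigma_2\leq Cg^2$, and we choose $K'$ with $2C_0\sigma_2\leq w'/4$. Then $\sigma_1'\leq Cg^2$, and $\sigma_1\leq w_1/8$ for small $g$. The remaining inequalities hold under (\ref{cond1}) for small $g$.

The fixed point satisfies (\ref{bV}) and (\ref{bV2}). The map depends on $\mu$ only through the scalar factor $e^{-s\mu}$ in $H_s$, $s\leq T$. Hence the fixed point is continuous in $\mu$.
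\end{proof}

\noindent
At $t=0$, the functional $V_{1,0}$ is local and symmetric. It thus defines numbers $\nu_c=\nu_c(\mu)$ and $\rho_c=\rho_c(\mu)$ by
\begin{align}\label{V0}
\sum_jV_{j,0}=\sum_y\Big[\tfrac12(\nu_c+g\eta_y^2)|\varphi_y|^2+gP(\varphi_y)-\tfrac g2\rho_c\,\eta_y^2\Big].
\end{align}
The function $\nu_c$ is continuous, with $|\nu_c|\leq Cg$. The flow describes the model (\ref{pressure}) at
\begin{align}
\nu(\mu):=\mu+\nu_c(\mu).
\end{align}

\para{The running coupling.} Define a quartic form $Q_t$ on $\mb R^{n+1}$ by $\Loc V_{2,t}=g\ms Q_t$, where $\ms Q_t=\sum_yQ_t(\Phi_y)$. Its coefficients are bounded by (\ref{bV}).

\begin{prop}\label{proprun}
If $t\leq T$ and $\mu\ell_t^2\leq1$, then $Q_t=P^+_\tau+O(g)$ with $\tau=g\log\ell_t$.
\end{prop}

\begin{proof}
We measure errors in the norm at the scale of the left hand side. Put $L=1+|\log(\ell_s/\ell_t)|$. By (\ref{bV2}), $V_{2,s}=g\ms Q_t+O(g^2L)$. Therefore
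\[
S_{3,s}=-\tfrac{g^2}2\{\ms Q_t,\ms Q_t\}_s+O(g^3\ell_s^{-2}L),\qquad S_{1,s}=\tfrac g2\mc D_s\ms Q_t+O(g^2\ell_s^{-2}L).
\]
We integrate the first over $s\leq t$, and the local part of the second over $s\geq t$. The factors $(\ell_s/\ell_t)^{\pm2}$ from Lemma \ref{lemnorm}(i) absorb $L$. With $d_t=\int_t^TH_s(0)\ud s$, we obtain
\begin{align*}
V_{3,t}&=-\tfrac{g^2}2\sum_{x,y}G_t(x-y)\,Q_t'(\Phi_x)\cdot Q_t'(\Phi_y)+O(g^3),\\
\Loc V_{1,t}&=-\tfrac g2\,d_t\sum_y\tr Q_t''(\Phi_y)+O(g^2).
\end{align*}
Insert these into $\Loc S_{2,t}$, noting that $\Loc\{V_1,V_2\}_t$ depends only on $\Loc V_1$ and $\Loc V_2$. This gives
\begin{align}\label{dQ}
\begin{split}
\partial_tQ_t={}&-\tfrac g2\Big[\sum_xG_t(x)H_t(x)\Big]\tr\big[(Q_t'')^2\big]\\
&+\tfrac g2\Big[d_te^{-t\mu}-H_t(0)\sum_xG_t(x)\Big]\,Q_t'\cdot(\tr Q_t'')'+O(g^2\ell_t^{-2}).
\end{split}
\end{align}
Let $\delta_t=\ell_t^{-4}+\ell_T^{-2}+\sqrt\mu\,\ell_t^{-1}$. We use (\ref{Hzero}), $\sum_xH_s(x)=e^{-s\mu}$, and $1-e^{-s\mu}\leq\sqrt{s\mu}$. The first bracket in (\ref{dQ}) is
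\[
\int_t^{2t}H_s(0)\ud s=(32\pi^2\ell_t^2)^{-1}+O(\delta_t).
\]
Both terms in the second bracket equal $(16\pi^2\ell_t^2)^{-1}+O(\delta_t)$, so their leading parts cancel. Since $\ud\tau=g\ud t/(2\ell_t^2)$, equation (\ref{dQ}) is (\ref{oneloop}) with an additional source. The total integral of the source is at most $C\int_0^t(g\delta_s+g^2\ell_s^{-2})\ud s\leq Cg$. Gronwall's inequality in $\tau$ finishes the proof.
\end{proof}

\section{Bounds on the free energy}\label{sbounds}

We return to the torus. A field on $\Lambda$ is regarded as a periodic field, and the sum over $y$ in (\ref{rep}) is restricted to one period. From now on $\eta$ is a constant, either real or purely imaginary. All functionals are even in $\eta$, so they remain real. Put
\[
E_t=\int_0^t\tfrac12\mc D_sV_{1,s}\ud s,\qquad V_t=E_t|\Lambda|+\sum_{j\leq k}V_{j,t}.
\]
Let $\mc D^\Lambda_s$ and $\{\cdot,\cdot\}_s$ be defined with the kernel of $e^{-sA}$ on $\Lambda$. The defect in Polchinski's equation is
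\begin{align}\label{defect}
\mc R_s=\partial_sV_s-\tfrac12\mc D_s^\Lambda V_s+\tfrac12\{V_s,V_s\}_s .
\end{align}
We also need the vector field $u_s=e^{-sA/2}\partial_\varphi V_s$, which satisfies $\{V_s,V_s\}_s=|u_s|^2:=\sum_{x,a}(u^a_{s,x})^2$. Let $\tilde u_s$ be obtained by clipping each $u^a_{s,x}$ to the interval $[-U_s,U_s]$, where $U_s=\sqrt k\,\ell_s^{-3}$.

The quantity to be estimated is the free energy
\begin{align}
\ff=p_0(\mu)-p(\nu(\mu),0),
\end{align}
where $p_0(\mu)$ is (\ref{pressure}) at $g=0$, $\nu=\mu$, $h=0$.

\para{Bound on the truncation error.} We call random fields $\Phi_s=(\varphi_s,\eta)$, $s\leq t$, \emph{regular} if, for large $N$,
\begin{align}\label{regular}
\Vert\nabla^\alpha\Phi^a_{s,x}\Vert_{4k}\leq C_2\sqrt k\ \ell_s^{-1-|\alpha|}\qquad\text{for all }s\leq t\text{ and all }x,a,\alpha .
\end{align}
Here $C_2$ is a numerical constant, large enough for the two applications below.

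\begin{lem}\label{lemerr}
Assume, with a sufficiently small $c$, that
\begin{align}\cond{cond2}
\epsilon\leq c,\qquad\tau_0\leq\epsilon/5 .
\end{align}
Then, for $t\leq T$ and regular fields,
\[
\limsup_{N\to\infty}\tfrac1{|\Lambda|}\int_0^t\E\big[|\mc R_s(\Phi_s)|+|(u_s-\tilde u_s)(\Phi_s)|^2\big]\ud s\ \leq\ Cke^{-k}\ \leq\ \sqrt g\,\ell_T^{-4}.
\]
\end{lem}

\begin{proof}
Fix $s,x,a$, and let $u^{(j)}$ be the contribution of $V_{j,s}$ to $u^a_{s,x}$. In (\ref{rep}), one of the $2j$ factors is replaced by $\nabla^{\alpha_i}$ of the kernel of $e^{-sA/2}$. By (\ref{Hbound}), this has $\ell^1$ norm at most $C\ell_s^{-|\alpha_i|}$. For $1\leq q\leq2k/j$, the inequalities of Minkowski and H\"older give
\begin{align}\label{uj}
\Vert u^{(j)}\Vert_q\leq Cj\,(C_2\sqrt k)^{2j-1}\ell_s^{-3}\Vert V_{j,s}\Vert_{\ell_s}\leq(2e)^{-j}U_s .
\end{align}
The last step uses (\ref{bV}), with $gk\leq\epsilon$ small for $j\geq2$, and $g$ small for $j=1$.

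By (\ref{flow}), $\mc R_s$ has two parts. The first arises because $\mc D^\Lambda_s$ contains the periodization of $H_s$ instead of $H_s$. By dominated convergence, its coefficients tend to zero in $\ell^1$, boundedly in $s$. So it contributes $o(|\Lambda|)$. The bracket commutes with periodization, and the second part is $\frac12\sum_{i+i'>k+1}\{V_{i,s},V_{i',s}\}_s$. By (\ref{uj}) with $q=2$, its $L^1$ norm is at most
\[
n|\Lambda|U_s^2\sum_{j>k+1}j(2e)^{-j}\leq n|\Lambda|U_s^2e^{-k}.
\]
For the clipping, put $\theta_j=2^{-j}U_s$. Then $|u^a_{s,x}-\tilde u^a_{s,x}|\leq\sum_j(|u^{(j)}|-\theta_j)_+$. By (\ref{uj}) with $q=2k/j\geq2$,
\[
\E(|u^{(j)}|-\theta_j)_+^2\leq\theta_j^2\ \E|u^{(j)}/\theta_j|^q\leq\theta_j^2e^{-2k}.
\]
Hence $\E|u_s-\tilde u_s|^2\leq n|\Lambda|U_s^2e^{-2k}$. Finally, $\int_0^\infty U_s^2\ud s=k/2$. The last inequality of the Lemma follows from $\tau_0\leq\epsilon/5$.
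\end{proof}

\para{Bound at the magnetization scale.} We now translate the field by a constant.

\begin{lem}\label{lemshift}
Let $t\leq T$ and $|M|,|\eta|\leq2g^{-1/4}\ell_t^{-1}$. If $\psi_t$ is as in Lemma \ref{lemmom}, then for large $N$,
\[
\tfrac1{|\Lambda|}\E V_t(M+\psi_t,\eta)=E_t+gQ_t(M,\eta)+O(\sqrt g\,\ell_t^{-4}).
\]
\end{lem}

\begin{proof}
Write $\ell=\ell_t$. By (\ref{moments}) and H\"older's inequality, any $F\in\mc V_j$ with $j\leq k$ satisfies
\[
\tfrac1{|\Lambda|}\E|F(M+\psi_t,\eta)|\leq\ell^{-4}\,C^j\,(g^{-j/2}+j^j)\,\Vert F\Vert_\ell .
\]
In units of $\ell^{-4}$, the contribution of $V_{1,t}$ is therefore $O(\sqrt g)$, and that of $(1-\Loc)V_{2,t}$ is $O(g)$. The terms with $j\geq3$ contribute at most
\[
Cg^{-1}\sum_{j=3}^k\big[(C\sqrt g)^j+(Cgj)^j\big]=O(\sqrt g),
\]
since $Cgk\leq\frac12$ under (\ref{cond2}). It remains to expand $gQ_t(M+\psi_{t,x},\eta)$ in $\psi_{t,x}$. The mean of the linear term tends to zero, and the higher terms contribute $O(\sqrt g\,\ell^{-4})$.
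\end{proof}

\para{Lower bound.} This is where Gaussian domination enters.

\begin{prop}\label{proplow}
Let $(\rho,M)$ be a phase at $\nu(\mu)$. Let $t\leq T$ and $v\in\mb R^n$, and put $M_s=v+e^{-s\mu}(M-v)$. Suppose that $\ell_s|M_s|\leq\sqrt k$ for all $s\leq t$, and that $|M_t|,|\eta|\leq g^{-1/4}\ell_t^{-1}$. Then
\begin{align}\label{lower}
\ff+\tfrac g2\eta^2(\rho-\rho_c)\ \geq\ \mu\,v\cdot M-\tfrac\mu2|v|^2+E_t+gQ_t(M_t,\eta)-C\sqrt g\,\ell_t^{-4}.
\end{align}
Moreover, every phase at $\nu(\mu)$ satisfies
\begin{align}\label{crude}
\tfrac\mu2|M|^2+gP(M)\leq Cg(1+|M|^2),\qquad\rho=|M|^2+O(1).
\end{align}
\end{prop}

\begin{proof}
Take a point of differentiability $(\nu',h)$ close to $(\nu(\mu),0)$, with $(\rho',M')$ close to $(\rho,M)$. Below, ``in the limit'' means first $N\to\infty$, and then $(\nu',h,\rho',M')\to(\nu(\mu),0,\rho,M)$.

Let $\gamma_s$ be the Gaussian measure with constant mean $v$ and covariance $e^{-sA}A^{-1}$. Let $f_0$ be the density, with respect to $\gamma_0$, of the measure of (\ref{pressure}) at $(\nu',h)$. It is a positive Schwartz function. Put $f_s=\E f_0(\cdot+\zeta_s)$, where $\zeta_s$ is a centered Gaussian field with covariance $\int_0^se^{-rA}\ud r$. Then $\partial_sf_s=\frac12\mc D^\Lambda_sf_s$.

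A sample of $\gamma_0$ is the sum of $\zeta_s$ and an independent sample of $\gamma_s$. Conditioning on this sum shows that $f_s\gamma_s$ is the law of
\[
\varphi_s=v+e^{-sA}(\phi-v)+\xi_s .
\]
Here $\phi$ has law $f_0\gamma_0$, and $\xi_s$ is an independent centered Gaussian field with covariance $e^{-sA}(1-e^{-sA})A^{-1}$. Thus $\varphi_s=v+e^{-s\mu}(M'-v)+\psi_s$, with $\psi_s$ as in Lemma \ref{lemmom}. For $M'$ close to $M$, the fields $(\varphi_s,\eta)$ are regular, and Lemma \ref{lemshift} applies at $s=t$.

Let $W_s=V_s+\log f_s$ and $\mc F_s=\int W_sf_s\ud\gamma_s$. The covariance of $\gamma_s$ has derivative $-e^{-sA}$, so
\begin{align*}
\partial_s\mc F_s&=\int(\partial_s-\tfrac12\mc D^\Lambda_s)(W_sf_s)\ud\gamma_s\\
&=\E\Big[\partial_sV_s-\tfrac12\mc D_s^\Lambda V_s-\{V_s,\log f_s\}_s-\tfrac12\{\log f_s,\log f_s\}_s\Big]\\
&=\E\Big[\mc R_s-\tfrac12\{W_s,W_s\}_s\Big]\ \leq\ \E\,\mc R_s .
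\end{align*}
Only the polynomial $V_s$ is integrated here, and never $e^{-V_s}$. So it does not matter whether $V_s$ is bounded below. Relative entropy is nonnegative, and hence
\begin{align}\label{entropy}
\mc F_0\geq\E V_t(\varphi_t,\eta)-\int_0^t\E|\mc R_s|\ud s .
\end{align}
By (\ref{V0}) and the explicit form of $f_0$, in the limit
\[
\tfrac1{|\Lambda|}\mc F_0\ \to\ \ff+\tfrac g2\eta^2(\rho-\rho_c)-\mu\,v\cdot M+\tfrac\mu2|v|^2 .
\]
Lemmas \ref{lemerr} and \ref{lemshift} now give (\ref{lower}).

For (\ref{crude}), use (\ref{entropy}) with $t=0$, $v=M$, $\eta=0$, where it needs no hypothesis on $M$. Expanding $V_0$ around $M'$ and using Lemma \ref{lemmom} at $t=0$, we get
\[
\ff\geq\tfrac\mu2|M|^2+gP(M)-Cg(1+|M|^2).
\]
Jensen's inequality for the centered Gaussian measure with covariance $A^{-1}$ gives $\ff\leq Cg$. The statement about $\rho$ is also a consequence of Lemma \ref{lemmom} at $t=0$.
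\end{proof}

\para{Upper bound.} Here the magnetization is a free parameter.

\begin{prop}\label{propup}
For all $t\leq T$ and all $M\in\mb R^n$ with $|M|\leq g^{-1/4}\ell_t^{-1}$,
\begin{align}\label{upper}
\ff\ \leq\ \tfrac\mu2e^{t\mu}|M|^2+E_t+gQ_t(M,0)+C\sqrt g\,\ell_t^{-4}.
\end{align}
\end{prop}

\begin{proof}
Set $\eta=0$. Let $\xi_t$ be a centered Gaussian field with covariance $e^{-tA}A^{-1}$. Run time backwards from $t$ to $0$, and let $\xi_s$ evolve by independent increments $e^{-sA/2}\ud B$, with $B$ a standard Brownian motion. Then $\xi_s$ has covariance $e^{-sA}A^{-1}$, and $\ff=-\lim|\Lambda|^{-1}\log\E e^{-V_0(\xi_0)}$. As a trial process we take the solution of
\[
\varphi_s=M+\xi_s-\int_s^te^{-rA/2}\,\tilde u_r(\varphi_r)\ud r .
\]
It exists because $\tilde u_r$ is bounded and locally Lipschitz. By (\ref{Hbound}), $\nabla^\alpha$ of the integral is bounded pointwise by
\[
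C\int_s^t\ell_r^{-|\alpha|}U_r\ud r\leq C\sqrt k\,\ell_s^{-1-|\alpha|}.
\]
Together with Lemma \ref{lemmom}, this shows that the fields $\varphi_s$ are regular.

By Girsanov's theorem, the relative entropy of the law of $\varphi$ with respect to that of $\xi$ is
\[
\mc H=\tfrac\mu2e^{t\mu}|M|^2|\Lambda|+\tfrac12\int_0^t\E|\tilde u_s|^2\ud s .
\]
The first term comes from the translation at time $t$. Jensen's inequality gives $-\log\E e^{-V_0(\xi_0)}\leq\E V_0(\varphi_0)+\mc H$. By It\^o's formula and (\ref{defect}),
\[
\E V_0(\varphi_0)=\E V_t(\varphi_t)+\int_0^t\E\Big[-\mc R_s+\tfrac12|u_s|^2-(u_s,\tilde u_s)\Big]\ud s .
\]
Adding $\mc H$ completes the square $\frac12|u_s-\tilde u_s|^2$. Since $\varphi_t=M+\xi_t$, the claim follows from Lemmas \ref{lemerr} and \ref{lemshift}.
\end{proof}

\section{Proof of the main theorem}\label{sproof}

\para{The exit time.} Let $\lambda(\tau)=\min_{|\ms e|=1}P_\tau(\ms e)$, and let $\langle P_\tau\rangle$ be the mean of $P_\tau$ over the unit sphere. The invariant quadratic form $\tr P_\tau''$ is constant on the sphere. Writing the Laplacian in polar coordinates shows that its value there is $4(n+2)\langle P_\tau\rangle$. By (\ref{normP}) and the equivalence of norms on quartic forms, $\langle P\rangle\geq c$. So $\langle P_\tau\rangle\geq c/2$ on $[0,\tau_0]$, if the constant in (\ref{cond1}) is small. Since $\tr[(P'')^2]\geq(\tr P'')^2/n$, we find $-C\leq\partial_\tau P_\tau(\ms e)\leq-c$ for all unit vectors $\ms e$. Under the condition
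\begin{align}\cond{cond3}
\lambda_0\leq c\,\tau_0/2,
\end{align}
it follows that
\begin{align}\label{exit}
0<\tau_*\leq\min\{C\lambda,\tau_0/2\},\qquad c\leq\frac{\lambda(\tau)}{\tau_*-\tau}\leq C\quad\text{for }\tau\in[0,\tau_0]\setminus\{\tau_*\}.
\end{align}

\para{Comparison of the two bounds.} Let $t\leq T$ with $\mu\ell_t^2\leq1$, and put $R=g^{-1/4}\ell_t^{-1}$ and $\tau=g\log\ell_t$. We combine (\ref{lower}) at $v=M$ with (\ref{upper}) and Proposition \ref{proprun}, and divide by $g$. The result is
\begin{align}\label{compare}
\tfrac\mu{2g}|M|^2+P^+_\tau(M,\eta)-\tfrac12\eta^2(\rho-\rho_c)\ \leq\ \tfrac\mu{2g}e^{t\mu}|\tilde M|^2+P_\tau(\tilde M)+C\sqrt g\,R^4 .
\end{align}
It holds for every phase $(\rho,M)$ at $\nu(\mu)$ and all $\tilde M,\eta$, provided that $|M|,|\tilde M|,|\eta|\leq R$.

\para{The forbidden range.} With a large constant $B$, to be fixed in paragraph \ref{pexist}, set
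\begin{align}
\hat\tau=\tau_*+B\sqrt g,\qquad\hat\ell=e^{\hat\tau/g},\qquad\hat\mu=g\,\hat\ell^{-2},\qquad\hat m=\tfrac12\sqrt{k\hat\mu}.
\end{align}
Since $\tau_*\leq\tau_0/2$, we have for small $g$
\begin{align}\label{sizes}
\hat\ell\leq\ell_T^{2/3},\qquad\hat\mu\,T\geq\ell_T^{1/2},\qquad\hat m\geq c\,\hat\ell^{-1}\geq g^{-1}\ell_T^{-1}.
\end{align}

\begin{lem}\label{lemgap}
Let $\mu\geq\hat\mu$, and let $(\rho,M)$ be a phase at $\nu(\mu)$. Then either $|M|\leq\ell_T^{-1}$, or else $\mu<1$ and $|M|^2>k\mu/4\geq\hat m^2$.
\end{lem}

\begin{proof}
If $\mu\geq1$, then $|M|^2\leq Cg$ by (\ref{crude}). So it suffices to show that $0<|M|^2\leq k\min\{\mu,1\}/4$ implies $|M|\leq\ell_T^{-1}$.

We apply Proposition \ref{proplow} with $t=T$, $\eta=0$ and $v=\ell_T^{-1}M/|M|$. To check its hypotheses, note that $|M_s|\leq\ell_T^{-1}+e^{-s\mu}|M|$ and
\[
\ell_s^2e^{-2s\mu}\min\{\mu,1\}\leq(1+s\mu)e^{-2s\mu}\leq1 .
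\]
Thus $\ell_s|M_s|\leq1+\frac12\sqrt k\leq\sqrt k$. Also $\ell_T|M_T|\leq2$ by (\ref{sizes}), and so $gQ_T(M_T,0)=O(g\ell_T^{-4})$. Comparing (\ref{lower}) with (\ref{upper}) at zero magnetization gives
\[
\mu\,\ell_T^{-1}|M|-\tfrac\mu2\ell_T^{-2}\leq C\sqrt g\,\ell_T^{-4}.
\]
As $\mu\ell_T^2\geq1$, this implies $|M|\leq\ell_T^{-1}$.
\end{proof}

\noindent
Call a phase \emph{small} if $|M|\leq\ell_T^{-1}$, and \emph{large} if $|M|\geq\hat m$. The function $\nu(\mu)$ is continuous and equals $\mu+O(g)$. So every $\nu\geq\nu(\hat\mu)$ is of the form $\nu(\mu)$ with $\mu\geq\hat\mu$. By the Lemma, all phases at such a $\nu$ are small or large, and for $\nu\geq2$ they are all small.

\para{Existence of the transition.}\label{pexist} Suppose that there is a small phase at $\nu(\hat\mu)$. Use (\ref{compare}) with $\mu=\hat\mu$, $\ell_t=\hat\ell$, $\eta=0$, and with $\tilde M$ a minimizer of $P_{\hat\tau}$ on the sphere of radius $R$. By (\ref{sizes}), the left hand side is at least $-C\ell_T^{-4}\geq-\sqrt gR^4$. Since $\hat\mu/g=\sqrt gR^2$, (\ref{exit}) shows that the right hand side is at most $(C-cB)\sqrt gR^4$. We fix $B$ so large that this is a contradiction. Then all phases at $\nu(\hat\mu)$ are large.

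The set of $\nu\geq\nu(\hat\mu)$ that have a large phase is therefore nonempty, closed and bounded. We define $\nu_*$ to be its maximum. For $\nu>\nu_*$ all phases are small, and so $m(\nu)\leq e^{-\tau_0/g}$ by (\ref{phases}). Letting $\nu\searrow\nu_*$ produces a small phase at $\nu_*$. There is also a large one. Hence $m:=m(\nu_*)\geq\hat m\geq c\,\hat\ell^{-1}$, which is the lower bound in (\ref{jump}).

\para{The size of the jump and the latent heat.} Choose $\mu\geq\hat\mu$ with $\nu(\mu)=\nu_*$. By Lemma \ref{lemgap}, $\mu\leq4m^2/k\leq Cgm^2$.

Assume first that $m\leq g^{-1/4}$. We work at the magnetization scale $\ell_t=g^{-1/4}/m$, so that $R=m$. Then
\[
1\leq\ell_t\leq Cg^{-1/4}\hat\ell\leq\ell_T,\qquad\mu\ell_t^2\leq C\sqrt g,\qquad\tau\leq\tau_*+C\sqrt g .
\]
Thus (\ref{compare}) applies to every phase at $\nu_*$. For a phase with $|M|=m$, and with $\tilde M=0$ and $\eta=0$, it gives $\lambda(\tau)\leq C\sqrt g$. By (\ref{exit}), we conclude $|\tau-\tau_*|\leq C\sqrt g$. Since $m=g^{-1/4}e^{-\tau/g}$, this proves the upper bound in (\ref{jump}).

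Now take any phase at $\nu_*$, and put $\tilde M=M$ and $\eta^2=\pm g^{1/4}m^2$. Both $\frac\mu{2g}(e^{t\mu}-1)|M|^2$ and $\ms b_\tau\eta^4$ are $O(\sqrt g\,m^4)$. So (\ref{compare}) and (\ref{Pplus}) give
\[
\pm g^{1/4}m^2\big(\ms a_\tau|M|^2-\rho+\rho_c\big)\leq C\sqrt g\,m^4 .
\]
As $\ms a_\tau=\ms a_{\tau_*}+O(\sqrt g)$, this means
\begin{align}\label{rho}
\rho=\text{const}+\ms a_{\tau_*}|M|^2+O(g^{1/4}m^2),
\end{align}
with the same constant for all phases at $\nu_*$.

If instead $m>g^{-1/4}$, then (\ref{crude}) gives $\lambda m^2\leq C$. In particular $\lambda\leq C\sqrt g$, so $\tau_*\leq C\sqrt g$, and the upper bound in (\ref{jump}) holds again. In this case $\ms a_{\tau_*}=1+O(\sqrt g)$, and (\ref{rho}) follows from the second part of (\ref{crude}).

Among the phases at $\nu_*$, the largest value of $|M|^2$ is $m^2$. The smallest is at most $\ell_T^{-2}\leq g^2m^2$. Therefore (\ref{rho}) and (\ref{phases}) imply (\ref{latent}), and Theorem \ref{mainthm} is proven.\qed

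\appendix
\section{Estimates for the kernels}

We have $H_t(x)=e^{-t\mu}(2\pi)^{-4}\int_{[-\pi,\pi]^4}e^{i\mathbf p\cdot x-t\omega(\mathbf p)}\ud\mathbf p$, with $\omega(\mathbf p)=\sum_i(2-2\cos\mathbf p_i)$. Shift each $\mathbf p_i$ by $\pm2i/\ell_t$, according to the sign of $x_i$. On the new contour $t\,\Re\,\omega\geq t\,\omega(\Re\,\mathbf p)-C$. For any product $\nabla^r$ of $r\leq2$ differences, this gives $|\nabla^rH_t(x)|\leq C\ell_t^{-4-r}e^{-2|x|/\ell_t}$. Hence
\begin{align}\label{Hbound}
\sup_x|\nabla^rH_t(x)|\leq C\ell_t^{-4-r},\qquad\sum_x|\nabla^rH_t(x)|\,e^{|x|/\ell_t}\leq C\ell_t^{-r}.
\end{align}
Periodization does not increase the $\ell^1$ norm. Laplace's method gives
\begin{align}\label{Hzero}
H_t(0)=e^{-t\mu}\big[(4\pi)^{-2}\ell_t^{-4}+O(\ell_t^{-6})\big].
\end{align}

\begin{proof}[Proof of Lemma \ref{lemnorm}]
Part (i) follows from the definition of the norm, because $\Loc$ discards the terms with $\boldsymbol\alpha\neq0$ and sets $\mathbf x=0$ in the others.

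For (ii), $\mc D_t$ replaces two of the $2j$ factors in (\ref{rep}) by $H_t$, which inherits their gradients. The diameter does not increase, and the first bound in (\ref{Hbound}) gives the claim. The bracket replaces one factor of $F$ and one factor of $\tilde F$ by $H_t(x)$, again with their gradients, and sums over $x$. The new diameter is at most $|x|$ plus the two old ones, and the second bound in (\ref{Hbound}) gives the claim.

For (iii), the case $\ell'\leq4\ell$ follows from (i), so let $\ell'\geq4\ell$. We treat each term of (\ref{rep}) separately.

Let $j=2$. A term with $\boldsymbol\alpha\neq0$ gains the factor $\ell/\ell'$ directly. In a term with $\boldsymbol\alpha=0$ and diameter $D$, write $\Phi_{y+x_i}-\Phi_y$ as a sum of gradients along a shortest path. The term minus its local part is then a sum of at most $3D$ terms, each with one gradient and diameter at most $2D$. The claim follows from $(D/\ell')e^{2D/\ell'}\leq C(\ell/\ell')e^{D/\ell}$.

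Let $j=1$. Since $F$ is symmetric, we may average each term with its image under the inversion. This changes diameters by at most $2$, so terms with two gradients need no further argument. Put $J(x)=\sum_y\Phi^a_y\Phi^b_{y+x}$. The other terms have the form $J(x)$ or $J(x+\ms u)-J(x)$, with $\ms u$ a coordinate vector, and the inversion maps $J(x)$ to $J(-x)$. We have
\begin{align*}
J(x)+J(-x)-2J(0)&=-\sum_y(\Phi^a_{y+x}-\Phi^a_y)(\Phi^b_{y+x}-\Phi^b_y),\\
J(x+\ms u)-J(x)+J(-x-\ms u)-J(-x)&=\sum_y(\Phi^a_{y-x}-\Phi^a_{y+x+\ms u})(\Phi^b_{y+\ms u}-\Phi^b_y).
\end{align*}
Expanding along paths gives at most $|x|^2$ terms in the first line and $2|x|+1$ in the second. Each has two gradients and diameter at most $|x|+1$. Their total weights at scale $\ell'$ are at most $C\ell^2e^{|x|/\ell}$ and $C\ell e^{|x|/\ell}$, respectively. Up to the constant, these are the weights of the original terms at scale $\ell$.
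\end{proof}

\end{document}
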